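\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}[thmintro]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\wid}{\operatorname{width}}

\title{The four-strand braid group has the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the braid group $B_4$ and the automorphism group $\Aut(F_2)$ have the Haagerup property. To do so, we show that the commutator subgroup of the pure braid group $P_4$ is an increasing union of hyperbolic, virtually special groups. As a consequence, the Haagerup property is preserved by extensions with kernel $F_2$, and holds for the mapping class groups of the five-punctured sphere and of the twice-punctured torus.
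\end{abstract}

\maketitle

\section*{Introduction}
A countable group has the \emph{Haagerup property}, or is \emph{a-T-menable}, if it admits a metrically proper action on a Hilbert space by affine isometries. This strong negation of Kazhdan's property (T) holds for amenable groups, free groups and Coxeter groups. Whether it holds for the braid groups $B_n$ is one of the problems collected in the 2001 monograph \cite[Section 7.2]{CCJJV}.

For $n\le 3$ the answer is positive, as $B_3$ is virtually $F_2\times\Z$. To our knowledge, no further case was known. Modulo its centre, $B_4$ is a subgroup of index two in $\Aut(F_2)$ \cite{DFG}, so the first open case is also the question of whether $\Aut(F_2)$ has the Haagerup property. We settle it.

\begin{thmintro}[see Theorem~\ref{thm:haagerup}]\label{thmintro:main}
The groups $B_4$ and $\Aut(F_2)$ have the Haagerup property.
\end{thmintro}

By contrast, $\Aut(F_2)$ surjects onto $\Z^2\rtimes \mathrm{GL}_2(\Z)$, the standard example of a group without the Haagerup property. Moreover, $\Aut(F_n)$ has property (T) for $n\ge4$ \cite{KNO,KKN,Nitsche}.

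\subsection*{Cubulating the commutator subgroup locally.}
A common way to prove the Haagerup property is to find a proper action on a CAT(0) cube complex. Gautero did this for the Formanek--Procesi group \cite{Gautero}, which, like the central quotient of the pure braid group $P_4$, is an extension of one free group by another. For braid groups there are obstacles. Huang, Jankiewicz and Przytycki \cite{HJP} and Haettel \cite{Haettel} showed that $B_4$ is not virtually cocompactly cubulated, and Wu and Ye recently showed that pure braid groups are in general not virtually special \cite{WuYe}. We therefore cubulate a sequence of subgroups of infinite index instead.

\begin{thmintro}[see Theorem~\ref{thm:union}]\label{thmintro:union}
The commutator subgroup of $P_4$ is an increasing union of word-hyperbolic groups, each of which is virtually compact special.
\end{thmintro}

Theorem~\ref{thmintro:main} follows, because the Haagerup property passes to increasing unions and to extensions with amenable quotient.

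\subsection*{Cutting a cycle of commuting elements.}
Our generating set resembles a construction of Jones, Mangioni and Sartori \cite{JMS}, which extends an argument of Clay \cite{Clay}. Given a cycle in the defining graph of an Artin group, they insert, between any two consecutive generators which do not commute, the generator of the centre of their dihedral subgroup. In the resulting cyclic sequence, neighbours generate copies of $\Z^2$. They use it to exclude splittings over $\Z$. For $B_4$, after squaring the standard generators, their sequence is
\[
\sigma_1^2,\qquad (\sigma_1\sigma_2)^3,\qquad \sigma_2^2,\qquad (\sigma_2\sigma_3)^3,\qquad \sigma_3^2 .
\]

We use these five elements as coordinates on $G=P_4/Z(P_4)$. They generate $G$ and give a basis of its abelianisation $\Z^5$. Apart from the five commutations, only one relation is needed. Cutting the cycle at any of its elements exhibits $G$ as an HNN extension, with that element as the stable letter. Because this works in all five directions, the part of the universal abelian cover lying over a box in $\Z^5$ is $\pi_1$-injective. The four elements left after a cut form a path of copies of $\Z^2$, and the group they generate does split over $\Z$. It follows that the group of a box is a finite graph of finitely generated free groups.

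It remains to see that this graph of groups is acylindrical, for then the theorems of Bestvina--Feighn and Wise apply. An element fixing many edges would give a curve on the four-punctured sphere whose images under many mapping classes all have small lifts to the homology cover. We exclude this using the unbounded discrepancy of circle rotations.

\subsection*{Consequences.}
Following \cite{JMS}, call a \emph{big chunk} of a graph a maximal connected induced subgraph without separating vertices.

\begin{corintro}\label{corintro}
The following groups have the Haagerup property.
\begin{enumerate}
\item Every countable group $E$ with a normal subgroup $F\cong F_2$ such that $E/F$ has the Haagerup property.
\item The mapping class groups of the five-punctured sphere and of the twice-punctured torus.
\item Every Artin group on a finite connected graph, each of whose big chunks is an edge or a triangle with labels $(2,3,3)$, $(2,3,4)$, $(3,3,3)$ or $(2,4,4)$.
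\end{enumerate}
\end{corintro}

\subsection*{Future directions.}
Our proof does not cover $B_n$ for $n\ge5$. There the commutator subgroup of $P_n$ contains $F_2\times F_2$, so it is not an increasing union of hyperbolic groups. The Haagerup property for all braid groups would follow from a positive answer to the next question.

\begin{question}
Does every finitely generated subgroup of $[P_n,P_n]$ virtually embed in a right-angled Artin group?
\end{question}

\subsection*{Organisation of the paper.}
Section~\ref{sec:background} states the results we quote. In Section~\ref{sec:cycle} we present $G$ on the five elements above, and in Section~\ref{sec:boxes} we exhaust its commutator subgroup by graphs of free groups. Section~\ref{sec:curves} contains the estimate on curves. In Section~\ref{sec:acyl} we deduce acylindricity and prove the results of this introduction.

\section{Background}\label{sec:background}
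\noindent All groups are countable and discrete. We need the following permanence properties.

\begin{lemma}[{see \cite[Chapters 1 and 6]{CCJJV} and \cite{NR}}]\label{lem:permanence}
Groups acting properly and cocompactly on CAT(0) cube complexes have the Haagerup property. The property passes to subgroups, finite direct products, free products and increasing unions. If $K\le E$ has it, and $K$ either has finite index or is normal with amenable quotient, then $E$ has it.
\end{lemma}

We call a graph of groups \emph{acylindrical} if there is a bound on the length of the segments of its Bass--Serre tree whose pointwise stabiliser is non-trivial.

\begin{thm}[Bestvina--Feighn \cite{BF}, Kapovich \cite{Kapovich}]\label{thm:combination}
Let $H$ be the fundamental group of a finite acylindrical graph of hyperbolic groups, whose edge groups are quasiconvex in the adjacent vertex groups. Then $H$ is hyperbolic, and the vertex groups are quasiconvex in $H$.
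\end{thm}

\begin{thm}[{Wise \cite[Theorem 13.3]{Wise}}]\label{thm:wise}
Let $H$ be a hyperbolic group. Suppose that $H$ is built from trivial groups by finitely many amalgamated products and HNN extensions, each over a finitely generated subgroup which is quasi-isometrically embedded in the group being formed. Then $H$ is virtually compact special.
\end{thm}

In particular, such a group has a finite-index subgroup acting properly and cocompactly on a CAT(0) cube complex.

\begin{cor}\label{cor:special}
The fundamental group of a finite acylindrical graph of finitely generated free groups is hyperbolic and virtually compact special.
\end{cor}

\begin{proof}
Finitely generated subgroups of free groups are quasiconvex. Every connected subgraph of groups is again acylindrical. Thus, by Theorem~\ref{thm:combination}, its fundamental group is hyperbolic and contains its edge groups as quasiconvex subgroups. Build the free vertex groups by HNN extensions over the trivial group, then add the edges one at a time, and apply Theorem~\ref{thm:wise}.
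\end{proof}

\section{The cycle of generators and centres}\label{sec:cycle}
\noindent Let $\sigma_1,\sigma_2,\sigma_3$ be the standard generators of $B_4$, and let
\[
A_{ij}=\sigma_{j-1}\cdots\sigma_{i+1}\,\sigma_i^2\,\sigma_{i+1}^{-1}\cdots\sigma_{j-1}^{-1},\qquad 1\le i<j\le4,
\]
be the standard generators of $P_4$. We recall some classical facts, for which we refer to \cite[Chapters 4 and 9]{FM}. The groups $B_4$ and $P_4$ have the same centre, generated by $A_{12}A_{13}A_{23}A_{14}A_{24}A_{34}$. Set $G=P_4/Z(P_4)$. Then $P_4\cong G\times\Z$, and $G$ is the pure mapping class group of the five-punctured sphere. Forgetting the fourth strand gives the Birman exact sequence
\begin{equation}\label{eq:birman}
1\longrightarrow N\longrightarrow G\longrightarrow P_3/Z(P_3)\longrightarrow 1 .
\end{equation}
Here $N$ is free on $A_{14},A_{24},A_{34}$, and the quotient is free on $A_{12},A_{23}$.

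\begin{notation}
Consider the following elements of $G$, with indices taken modulo $5$:
\[
g_1=\sigma_1^2,\quad g_2=(\sigma_1\sigma_2)^3,\quad g_3=\sigma_2^2,\quad g_4=(\sigma_2\sigma_3)^3,\quad g_5=\sigma_3^2 .
\]
Put $w=g_3^{-1}g_4$ and $Q=\langle g_1,g_3\rangle$, and let $\rho$ be the word
\[
\rho=g_1\,g_2^{-1}g_3\,g_4^{-1}g_5\,g_1^{-1}g_2\,g_3^{-1}g_4\,g_5^{-1}.
\]
\end{notation}

Presentations like the next one are familiar in Grothendieck--Teichm\"uller theory (see e.g.\ \cite{LS}). We include a proof, as we need the exact form of the relator.

\begin{lemma}\label{lem:presentation}
We have
\[
G=\langle\, g_1,\dots,g_5\mid [g_i,g_{i+1}]\ \ (i\in\Z/5\Z),\ \ \rho\,\rangle .
\]
Moreover $G=N\rtimes Q$, where $N$ is free on $g_2,w,g_5$ and $Q$ is free on $g_1,g_3$.
\end{lemma}

\begin{proof}
Let $G^*$ be the group with this presentation. After substituting $g_4=g_3w$, its relations are equivalent to
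\begin{align*}
g_1g_2g_1^{-1}&=g_2, & g_1wg_1^{-1}&=g_5g_2wg_5^{-1}g_2^{-1}, & g_1g_5g_1^{-1}&=g_5,\\
g_3g_2g_3^{-1}&=g_2, & g_3wg_3^{-1}&=w, & g_3g_5g_3^{-1}&=w^{-1}g_5w .
\end{align*}
Each row defines an automorphism of the free group on $g_2,w,g_5$. Hence $G^*=F(g_2,w,g_5)\rtimes F(g_1,g_3)$.

We check that the relations hold in $G$. The commutations hold because $g_2$ is central in $\langle\sigma_1,\sigma_2\rangle$, $g_4$ is central in $\langle\sigma_2,\sigma_3\rangle$, and $\sigma_1$ commutes with $\sigma_3$. Since $g_2=A_{12}A_{13}A_{23}$ and $g_4=A_{23}A_{24}A_{34}$, in $G$ we have
\begin{equation}\label{eq:basis}
g_2^{-1}=A_{14}A_{24}A_{34},\qquad w=A_{24}A_{34},\qquad g_5=A_{34}.
\end{equation}
Conjugating the relation $[g_2,g_3]=1$ by $\sigma_3$ shows that $A_{12}A_{14}A_{24}=g_1g_2^{-1}g_5^{-1}$ commutes with $A_{24}=wg_5^{-1}$. As $g_1$ commutes with $g_2$ and $g_5$, this reads
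\[
g_2^{-1}g_5^{-1}(g_1wg_1^{-1})g_2=wg_5^{-1},
\]
which is the remaining relation.

We obtain a homomorphism $G^*\to G$. It maps $F(g_2,w,g_5)$ isomorphically onto $N$ by \eqref{eq:basis}, and induces an isomorphism from $F(g_1,g_3)$ to the quotient in \eqref{eq:birman}. So it is an isomorphism.
\end{proof}

\begin{rem}[Symmetry]\label{rem:symmetry}
The substitution $g_i\mapsto g_{i+1}$ permutes the commutators, and rotates the cyclic word $\rho$ by six letters. It therefore defines an automorphism of the presentation complex.
\end{rem}

\begin{notation}
Let $h\colon G\to\Z^5$ send $g_i$ to the $i$-th basis vector. By Lemma~\ref{lem:presentation} this is the abelianisation map. Its kernel is $K=[G,G]\cong[P_4,P_4]$. The vectors $h(g_2),h(w),h(g_5),h(g_1),h(g_3)$ form a basis of $\Z^5$, so
\[
\Z^5=h(N)\oplus h(Q),\qquad N\cap K=[N,N],\qquad Q\cap K=[Q,Q].
\]
\end{notation}

The next lemma is a special case of a result of \cite{SDS}.

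\begin{lemma}\label{lem:path}
Let $L=\langle g_2,g_3,g_4,g_5\rangle\le G$. Then $L\cap K$ is free.
\end{lemma}

\begin{proof}
We have $L=N\rtimes\langle g_3\rangle$, which is presented by the second row of relations in the proof of Lemma~\ref{lem:presentation}. These are the three commutations along the path $g_2,g_3,g_4,g_5$. Hence
\[
L=\langle g_2,g_3\rangle *_{\langle g_3\rangle}\langle g_3,g_4\rangle *_{\langle g_4\rangle}\langle g_4,g_5\rangle .
\]
The three factors are copies of $\Z^2$ on which $h$ is injective. So $L\cap K$ acts freely on the Bass--Serre tree.
\end{proof}

\section{An exhaustion of the commutator subgroup}\label{sec:boxes}
\noindent Let $X$ be the presentation complex from Lemma~\ref{lem:presentation}. Let $\widetilde X$ be its universal cover, with vertex set $G$, and let $\widehat X=K\backslash\widetilde X$, with vertex set $\Z^5$. On vertices, the covering $\widetilde X\to\widehat X$ is the map $h$. The one-skeleton of $\widehat X$ is the standard grid.

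The generator $g_1$ occurs in three relators. Up to inversion, each has the form $g_1rg_1^{-1}s^{-1}$, where $(r,s)$ is one of
\[
(g_2,\,g_2),\qquad (g_5,\,g_5),\qquad (g_2^{-1}g_3g_4^{-1}g_5,\ g_5g_4^{-1}g_3g_2^{-1}).
\]
Let $X_1\subset X$ be the subcomplex of cells not involving $g_1$. Then $X$ is obtained from $X_1$ by attaching $R_1\times[0,1]$, where $R_1$ is a rose with three petals. One end is attached along the words $s$, and the other along the words $r$. The words $s$ represent the elements of
\[
\mathcal S=\{\,g_2,\ g_5,\ g_5w^{-1}g_2^{-1}\,\},
\]
which is a free basis of $N$. Hence $R_1=R_1\times\{\frac12\}$ is $\pi_1$-injective in $X$. By Remark~\ref{rem:symmetry}, for every $i$ there is a similar decomposition
\begin{equation}\label{eq:decomposition}
X=X_i\cup\big(R_i\times[0,1]\big),\qquad\text{with $\pi_1R_i\to G$ injective.}
\end{equation}

\begin{defn}[Boxes]
A \emph{box} is a product $D\subset\Z^5$ of five finite non-empty intervals of integers. An \emph{$i$-slice} of $D$ is a box obtained by fixing the value of the $i$-th coordinate in $D$. We let $X_D\subset\widehat X$ be the union of the cells all of whose vertices lie in $D$. This is a finite connected complex, and we put $H_D=\pi_1X_D$.
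\end{defn}

\begin{lemma}\label{lem:splitting}
For every box $D$ and every $i$, the decomposition \eqref{eq:decomposition} induces a splitting of $H_D$ as a finite graph of groups. Its vertex groups are the groups $H_{D'}$, where $D'$ runs over the $i$-slices of $D$. Its edge groups are finitely generated and free.
\end{lemma}

\begin{proof}
Let $Y$ be the intersection of $X_D$ with the preimage of $R_i$. It is a finite graph, with a vertex for each $g_i$-edge of $X_D$, and an edge for each two-cell of $X_D$ involving $g_i$. Every cell of $X_D$ not involving $g_i$ has constant $i$-th coordinate. So $X_D$ is obtained by attaching $Y\times[0,1]$ to the disjoint union of the complexes $X_{D'}$.

Each component of $Y$ is a connected subgraph of a cover of $R_i$. It is therefore $\pi_1$-injective in $R_i$, and hence in $X$. Up to homotopy, its map to $X$ factors through each of its two attaching maps, so these are $\pi_1$-injective as well.
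\end{proof}

The following argument is in the spirit of Magnus's treatment of one-relator groups (see \cite[Chapter IV.5]{LyndonSchupp}), applied in five directions in turn.

\begin{prop}\label{prop:injective}
For every box $D$, the inclusion $X_D\subset\widehat X$ is $\pi_1$-injective. Consequently, $K$ is the increasing union of the groups $H_{D_n}$, where $D_n=\{-n,\dots,n\}^5$.
\end{prop}

\begin{proof}
Suppose that the box $D^+$ is obtained from $D$ by adding one $i$-slice. In the splitting of $H_{D^+}$ given by Lemma~\ref{lem:splitting} for this $i$, the subcomplex $X_D$ corresponds to a connected subgraph of groups. Thus $H_D\to H_{D^+}$ is injective.

Every box containing $D$ is reached by finitely many such steps. Since every compact subset of $\widehat X$ lies in some $X_{D_n}$, both statements follow.
\end{proof}

\begin{cor}\label{cor:freegraph}
For $i=1$, the splitting of Lemma~\ref{lem:splitting} is a finite graph of finitely generated free groups.
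\end{cor}

\begin{proof}
Let $D'$ be a $1$-slice. The group $H_{D'}$ is finitely generated, and embeds in $K$ by Proposition~\ref{prop:injective}. As $X_{D'}$ has no $g_1$-edges, its image lies in a conjugate of $L\cap K$, which is free by Lemma~\ref{lem:path}.
\end{proof}

\section{Curves on the four-punctured sphere}\label{sec:curves}
\noindent In this section we measure how far an element of $[N,N]$ travels in the abelianisation of $N$, and study how this changes under conjugation by $Q$.

\begin{defn}[Width]
Let $\mathcal T$ be the Cayley tree of $N$ with respect to $\mathcal S$. For $1\neq f\in[N,N]$, let $\wid(f)$ be the diameter, in the supremum norm, of the image under $h$ of the vertex set of the axis of $f$ in $\mathcal T$. It is finite because $h(f)=0$.
\end{defn}

\begin{prop}\label{prop:width}
For every $d\ge0$ there is $m=m(d)$ with the following property. For every $1\ne f\in[N,N]$, each coset of $[Q,Q]$ in $Q$ contains at most $m$ elements $q$ such that $\wid(q^{-1}fq)\le d$.
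\end{prop}

The point is that $m$ does not depend on $f$. The proof uses the flat model of the four-punctured sphere (see \cite[Section 2.2.5]{FM}). Let $\Lambda$ be the group of maps $x\mapsto\pm x+2v$ of $\R^2$, with $v\in\Z^2$, and put
\[
\Sigma=(\R^2-\Z^2)/\Lambda .
\]
This is a four-punctured sphere made of two unit squares. Its pure mapping class group is $\Gamma(2)/\{\pm I\}$, acting linearly, where $\Gamma(2)\le \mathrm{SL}_2(\Z)$ is the congruence subgroup of level two. By \eqref{eq:birman} we may identify $N$ with $\pi_1\Sigma$, and $Q$ with $\Gamma(2)/\{\pm I\}$, so that conjugation by $q$ and the linear map $q$ induce the same outer automorphism of $N$.

Let $e_1$ and $e_2$ be the images in $\Sigma$ of $(0,1)\times\{0\}$ and $\{0\}\times(0,1)$, co-oriented upwards and rightwards respectively. The preimage of $e_1$ lies on the lines $y\in2\Z$, and an upward crossing at the point $(x,y)$ has sign $(-1)^{\lfloor x\rfloor}$. The preimage of $e_2$ lies on the lines $x\in2\Z$, and a rightward crossing at $(x,y)$ has sign $(-1)^{\lfloor y\rfloor}$.

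\begin{defn}[Drift]
Let $\gamma$ be an open straight segment or ray in $\R^2-\Z^2$. For $j=1,2$, record in order the signs of the transverse crossings of $\gamma$ with the preimage of $e_j$. The \emph{drift} of $\gamma$ is the supremum of the absolute values of the sums of consecutive terms in either of these two sequences.
\end{defn}

The irrational case of the next lemma is a special case of Kesten's theorem on bounded remainder intervals \cite{Kesten}. The proof by eigenfunctions goes back to Furstenberg, Keynes and Shapiro \cite{FKS}.

\begin{lemma}\label{lem:ray}
Every open ray in $\R^2-\Z^2$ has infinite drift.
\end{lemma}

\begin{proof}
Suppose first that the ray has direction $(a,b)$, with $a,b$ coprime integers. By the symmetry between the coordinates, we may assume that $b$ is odd. Successive crossings with the lines $y\in2\Z$ have abscissae differing by $2a/|b|$, so their signs are periodic with period $|b|$. The sum over a period is odd, hence non-zero, and the drift is infinite.

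Now suppose that the slope is irrational. Up to an overall sign, the signs of the crossings with $e_1$ are $\phi(\tau^kt_0)$, for $k\ge0$. Here $t_0\in\R/\Z$, the map $\tau$ is an irrational rotation of $\R/\Z$, and $\phi$ equals $1$ on $[0,\frac12)$ and $-1$ on $[\frac12,1)$. Put $S_n=\sum_{k<n}\phi\circ \tau^k$.

If the drift is at most $C$, then $|S_n|\le C$ on the forward orbit of $t_0$, which is dense. Since $S_n$ is locally constant outside a finite set, $|S_n|\le C$ almost everywhere. So $u=\limsup_nS_n$ is measurable and almost everywhere integer-valued, and $u=\phi+u\circ \tau$. The function $(-1)^u$ then changes sign under $\tau$. It is thus a non-constant $\tau^2$-invariant function, contradicting the ergodicity of $\tau^2$.
\end{proof}

A \emph{primitive segment} is an open segment in $\R^2-\Z^2$ with both endpoints in $\Z^2$.

\begin{lemma}\label{lem:slopes}
For every $C\ge0$, the primitive segments of drift at most $C$ have only finitely many slopes.
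\end{lemma}

\begin{proof}
Otherwise there are such segments $\gamma_n$ with pairwise distinct slopes, so their lengths tend to infinity. After translating by $2\Z^2$ and passing to a subsequence, they start at a common point $o$. We may also assume that their directions converge to a direction $\theta$, strictly from one side.

If $\theta$ has irrational slope, let $\gamma$ be the open ray from $o$ in direction $\theta$. If the slope is rational, translate this ray slightly towards the side of the $\gamma_n$, by less than the distance to the next parallel line meeting $\Z^2$. Then remove an initial segment of length one, and call the result $\gamma$.

In both cases $\gamma$ avoids $\Z^2$. Consider a line $y=2k$ or $x=2k$ which $\gamma$ crosses. For large $n$, the segment $\gamma_n$ crosses it between the same two lattice points, and so with the same sign. Hence every finite string of consecutive signs of $\gamma$ occurs in some $\gamma_n$. Thus $\gamma$ has drift at most $C$, contradicting Lemma~\ref{lem:ray}.
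\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:width}]
Let $\Omega$ be the metric completion of the universal cover of $\Sigma$. It is a simply connected square complex in which the link of every vertex is a line, so it is CAT(0). The group $N$ acts on $\Omega$, freely away from the vertices, and the vertex stabilisers are generated by loops around punctures. A \emph{saddle connection} is a geodesic segment between two vertices, with no vertex in its interior. Its interior projects to a primitive segment in the plane, so it has a rational slope and a drift.

For $1\neq f\in[N,N]$, let $\Theta(f)\subset\mathbb Q\cup\{\infty\}$ be the set of slopes of the saddle connections which lie on some axis of $f$ in $\Omega$.

\begin{claim}\label{claim:equivariant}
The set $\Theta(f)$ is non-empty, and $\Theta(q^{-1}fq)=q^{-1}\Theta(f)$ for all $q\in Q$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:equivariant}]
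Non-trivial powers of loops around punctures are non-zero in $H_1(\Sigma)$, so $f$ fixes no point of $\Omega$. Automorphisms of a CAT(0) square complex are semisimple \cite{Bridson}, so $f$ has an axis. If this axis contains no vertex, it projects to a closed straight line in $\Sigma$. The parallel closed lines fill an annulus, which lifts to a flat strip whose boundary lines are axes of $f$ containing vertices. Any axis through a vertex $v$ also passes through $fv$, so it contains a saddle connection.

A concatenation of saddle connections is geodesic exactly when consecutive ones meet at an angle of at least $\pi$. A lift to $\Omega$ of a linear map preserves this condition, since on links it is monotone and commutes with translation by $\pi$. So it sends axes through vertices to axes through vertices, and acts linearly on slopes. As $\Theta(f)$ only depends on the conjugacy class of $f$ in $N$, the formula follows.
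\end{proof}

\begin{claim}\label{claim:drift}
There is a constant $c$, independent of $f$, such that every saddle connection on an axis of $f$ has drift at most $c(\wid(f)+1)$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:drift}]
Fix once and for all an $N$-equivariant map $\mathcal T\to\Omega$ which avoids the vertices of $\Omega$, is transverse to its edges, and sends the vertices of $\mathcal T$ into open squares. Algebraic intersection with $e_j$ defines a homomorphism $\varepsilon_j\colon N\to\Z$. It also defines an integer-valued function $\widetilde\varepsilon_j$ on the squares of $\Omega$, which changes by the sign of the crossing across each lift of $e_j$, and does not change across other edges. We have $\widetilde\varepsilon_j(nS)=\varepsilon_j(n)+\widetilde\varepsilon_j(S)$ for every $n\in N$ and every square $S$.

Let $\beta$ be the image in $\Omega$ of the axis of $f$ in $\mathcal T$. The homomorphism $\varepsilon_j$ factors through $h|_N$, and the image of each edge of $\mathcal T$ crosses boundedly many edges of $\Omega$. So there is a constant $c$ such that $\widetilde\varepsilon_j$ varies by at most $c(\wid(f)+1)$ on the squares met by $\beta$.

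Let $\gamma$ be a saddle connection on an axis $\ell$ of $f$, and let $e$ be a closed edge whose interior $\gamma$ crosses transversely. The edge $e$ is convex, so $\ell$ meets it only once. Moreover $e$ separates $\Omega$ into two components, and therefore it separates the two ends of $\ell$. The path $\beta$ is $f$-periodic, so it stays at bounded distance from $\ell$, and must cross $e$ too. Hence $\beta$ meets both squares adjacent to $e$. A sum of consecutive signs along $\gamma$ is the difference of the values of $\widetilde\varepsilon_j$ on two such squares, which proves the claim.
\end{proof}

Given $d$, let $\mathcal F$ be the set of slopes of the primitive segments of drift at most $c(d+1)$. It is finite by Lemma~\ref{lem:slopes}, and we put $m=|\mathcal F|$. Given $f$, choose $\theta\in\Theta(f)$. By the two claims, if $\wid(q^{-1}fq)\le d$ then $q^{-1}\theta\in\mathcal F$.

Finally, $\Gamma(2)/\{\pm I\}$ is the fundamental group of the thrice-punctured sphere $\mathbb H^2/\Gamma(2)$. The stabiliser of $\theta$ is generated by a loop around a cusp, so it meets $[Q,Q]$ trivially. Thus $q\mapsto q^{-1}\theta$ is injective on each coset of $[Q,Q]$, and at most $m$ elements of the coset are sent into $\mathcal F$.
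\end{proof}

\section{Acylindricity and the Haagerup property}\label{sec:acyl}
\noindent We now return to the groups of boxes. Let $D$ be a box containing the origin, and let $T_D$ be the Bass--Serre tree of the splitting of $H_D$ from Corollary~\ref{cor:freegraph}.

\begin{prop}\label{prop:acyl}
Let $d$ be the diameter of $D$ in the supremum norm. Every non-trivial element of $H_D$ fixes at most $m(d)\cdot|D|$ edges of $T_D$. In particular, the splitting is acylindrical.
\end{prop}

\begin{proof}
Consider the preimage of the rose $R_1$ in $\widetilde X$. Its vertices are the midpoints of the edges from $x$ to $xg_1$, for $x\in G$, and we label such a vertex by $x$. Its edges join $x$ to $xs$, for $s\in\mathcal S$. Its components are therefore trees $W_q$, indexed by $q\in Q$, where $W_q$ has vertex set $qN$. The stabiliser of each $W_q$ in $G$ is $N$. The map $n\mapsto qn$ identifies $\mathcal T$ with $W_q$, and under this identification an element $f\in N$ acts as $q^{-1}fq$.

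By Proposition~\ref{prop:injective}, the universal cover $\widetilde X_D$ of $X_D$ is the component of the preimage of $X_D$ in $\widetilde X$ containing the vertex $1$. The edges of $T_D$ are the components of the graphs $W_q\cap\widetilde X_D$.

Let $1\neq f\in H_D$ fix the edge given by a component $U$ of $W_q\cap\widetilde X_D$. Then $f$ stabilises $W_q$, so $f\in N\cap K=[N,N]$. The $f$-invariant subtree $U$ contains the axis of $f$ in $W_q$. Hence $U$ is determined by $f$ and $q$, and it suffices to count the possible $q$.

For every vertex $n$ on the axis of $q^{-1}fq$ in $\mathcal T$, the vertex $qn$ lies in $\widetilde X_D$. In other words,
\[
h(q)+h(n)\in D .
\]
This has two consequences. First, $\wid(q^{-1}fq)\le d$. Second, $h(q)$ lies in the projection of $D$ to the summand $h(Q)$ of $\Z^5=h(N)\oplus h(Q)$, so $q$ lies in one of at most $|D|$ cosets of $[Q,Q]$. Proposition~\ref{prop:width} now gives the bound.
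\end{proof}

\begin{thm}\label{thm:union}
The group $K\cong[P_4,P_4]$ is an increasing union of hyperbolic, virtually compact special groups.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:injective}, $K$ is the increasing union of the groups $H_{D_n}$. By Corollary~\ref{cor:freegraph} and Proposition~\ref{prop:acyl}, each of them is the fundamental group of a finite acylindrical graph of finitely generated free groups. Now apply Corollary~\ref{cor:special}.
\end{proof}

\begin{thm}\label{thm:haagerup}
The groups $G$, $B_4$ and $\Aut(F_2)$ have the Haagerup property.
\end{thm}

\begin{proof}
We use Lemma~\ref{lem:permanence} throughout. By Theorem~\ref{thm:union}, $K$ has the Haagerup property. Since $G/K\cong\Z^5$ is amenable, so does $G$. The group $P_4\cong G\times\Z$ has finite index in $B_4$. Finally, $G$ has finite index in $B_4/Z(B_4)$, which is isomorphic to a subgroup of index two in $\Aut(F_2)$ by \cite{DFG}.
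\end{proof}

\begin{proof}[Proof of Corollary~\ref{corintro}]
(1) As $F$ has trivial centre, conjugation and projection give an embedding of $E$ in $\Aut(F)\times E/F$.

(2) The mapping class group of the five-punctured sphere contains $G$ with finite index. By the Birman exact sequence, the pure mapping class group of the twice-punctured torus has a normal subgroup $F_2$ with virtually free quotient $\mathrm{SL}_2(\Z)$, so (1) applies.

(3) We use induction on the number of vertices of the defining graph $\Gamma$. Suppose first that $\Gamma$ is a single big chunk. The Artin group of an edge is virtually the direct product of a free group and $\Z$. The four triangles give the Artin groups of types $A_3$, $B_3$, $\widetilde A_2$ and $\widetilde C_2$, each of which embeds in the four-strand braid group \cite{KP,Allcock}.

Otherwise $\Gamma$ has a separating vertex $v$. Then $A_\Gamma=A_{\Gamma_1}*_{\langle v\rangle}A_{\Gamma_2}$, where $\Gamma_1$ and $\Gamma_2$ are smaller graphs satisfying the hypothesis. The map $A_\Gamma\to\Z$ sending every generator to $1$ restricts to an isomorphism on $\langle v\rangle$. Its kernel therefore acts freely and transitively on the edges of the Bass--Serre tree, and is the free product of a subgroup of $A_{\Gamma_1}$ and a subgroup of $A_{\Gamma_2}$. By induction and Lemma~\ref{lem:permanence}, this kernel has the Haagerup property, and hence so does $A_\Gamma$.
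\end{proof}

\end{document}
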